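\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\sa}{\mathsf a}
\newcommand{\sC}{\mathsf C}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Phonons and Debye's law in anharmonic quantum crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

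\begin{document}
\maketitle

\begin{abstract}
Oscillating quantum lattice systems without binding forces are studied in any
dimension, for uniformly convex anharmonic interactions of finite range and
arbitrary strength. Debye's law is proved for these crystals with its exact
constant: in the thermodynamic limit the thermal part of the free energy
density is asymptotic to $-\sigma T^{d+1}$ at low temperatures $T$, where
$\sigma$ is fixed by the elastic constants of the interacting ground state. The
excitation energies are bounded below linearly in the crystal momentum, and
there are asymptotically sharp phonon branches. On large scales, the real time
correlations in the ground state converge to those of the free phonon field on
its resolvent algebra. The proof of Debye's law rests on a formula for the
partition function in terms of the periodic orbit of a stochastic flow.
\end{abstract}

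\section{Introduction}

This article deals with the low energy behavior of oscillating lattice systems
whose particles are not tied to fixed positions in space. Buchholz \cite{Bu}
treated lattices of harmonically bound particles with bounded interactions in
the framework of the resolvent algebra \cite{BuGr}. He constructed their
dynamics, ground states and high temperature equilibrium states, and he named
quantum crystals as a further field of application. Related investigations
concern bounded perturbations of harmonic lattices \cite{NaSchSiStZa,KaMa} or
anharmonic binding forces \cite{AlKoKoRo,LeSi}. In a solid, however, the energy
depends only on the relative positions of the atoms. There is no energy gap,
and the basic question about the ground and equilibrium states is whether they
exhibit sound quanta and the thermal behavior which goes with them.

The expected answer is due to Debye \cite{De}. At low temperatures $T$ a
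$d$-dimensional crystal should behave like an ideal gas of phonons, so that its
free energy per site differs from the ground state energy per site by
\begin{equation}\label{e1.1}
-\sigma\,T^{d+1}\,\big(1+o(1)\big)\,,\qquad
\sigma=\frac{(d-1)!\,\zeta(d+1)}{(2\pi)^d}\sum_i\int_{S^{d-1}}\frac{du}{c_i(u)^d}\,.
\end{equation}
Here $c_i(u)$ are the velocities of sound in the direction $u$, computed from
the static elastic constants. For harmonic crystals this is an elementary
calculation. In an anharmonic crystal the zero point motion keeps the
anharmonic forces at full strength down to $T=0$, and it changes the elastic
constants. That \eqref{e1.1} holds nevertheless has been argued in perturbation
theory \cite{BaKl}. We are not aware of a proof for any genuinely anharmonic
crystal.

We prove \eqref{e1.1} for uniformly convex interactions of finite range and
polynomial growth, in any dimension and for any number of components of the
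displacement (Theorem~\ref{t6.5}). Planck's constant, the mass and the coupling
constants are fixed, and the thermodynamic limit is taken first. The elastic
constants are the second derivatives of the exact ground state energy density
with respect to the strain; their existence is part of the result. We also show
that the phonons counted in \eqref{e1.1} appear in the energy-momentum spectrum
(Theorem~\ref{t4.3}) and govern the real time dynamics on large scales
(Theorem~\ref{t5.2}).

The closest rigorous result of this kind is the spin wave law for the free
energy of the Heisenberg ferromagnet \cite{CoGiSe}, where the ground state and
the magnon dispersion are known explicitly. For Bose gases, the phonon
contribution to the free energy has been studied in a dilute limit
\cite{HaHaNaSeTr}. For classical convex gradient models, Gaussian scaling
limits were established in \cite{NaSp,GiOlSp} and the $C^2$ regularity of the
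surface tension in \cite{ArWu}; Theorem~\ref{t5.2} and Proposition~\ref{p3.4}
are quantum relatives of these results. Goldstone modes have been described by
fluctuation operators in \cite{MiVe}. A Gaussian scaling limit does not yield
Debye's law, however, because it does not exclude other low lying excitations.
Moreover, one has to find a quantity of order $T^{d+1}$ on top of a ground
state energy of order one which cannot be computed.

We avoid this subtraction by an exact identity. The ground state wave function
$e^{-\Phi}$ determines a stochastic flow, which is contractive. For noise of
period $\beta=1/T$ the flow has a unique periodic orbit, and
\begin{equation}\label{e1.2}
\Tr e^{-\beta(H-E_0)}=\EE\,\det(1-M)^{-1}\,,
\end{equation}
where $M$ is the time ordered exponential of $-\Phi''$ along this orbit. The
change of variables behind \eqref{e1.2} is known in supersymmetry as the
Nicolai map \cite{Ni,PaSo}. The right hand side has the form of Planck's
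formula, so it suffices to know $\Phi''$ to leading order at long wavelengths.
This is a homogenization problem, which we solve with correctors depending only
on the past of the noise. We rely on the log-concavity results of Brascamp and
Lieb \cite{BrLi}, on the description of ground states by stochastic control
\cite{Ho}, and on the linear quadratic problem with random coefficients
\cite{Bi}. Convex control problems in infinite volume were used for Euclidean
fields in \cite{BaGu}. Primal and dual correctors are classical tools of
homogenization \cite{JiKoOl}.

The models and some basic identities are presented in Sec.~2. The elastic
constants are constructed in Sec.~3. Sec.~4 contains the central estimate for
$\Phi''$ and its spectral consequences, and Sec.~5 the scaling limit of the
dynamics. Debye's law is proved in Sec.~6, which does not depend on Sec.~5. We
close with remarks on the scope of the results.

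\section{Preliminaries}

Let $\Lambda=\{0,\dots,\ell-1\}^d\subset\ZZ^d$, with periodic boundary
conditions, and let $N=\ell^d$. At each site $x$ there is a particle with
displacement $q(x)\in\RR^n$ and momentum $p(x)$. The mass and the constants of
Planck and Boltzmann are put equal to $1$. We fix a finite set
$\cB\subset\ZZ^d$ of bonds, containing the $d$ unit vectors, and write
$$
\nabla q(x)\doteq\big(q(x+b)-q(x)\big)_{b\in\cB}\in\MM\doteq(\RR^n)^{\cB}\,.
$$
A site $x$ is a \emph{boundary site} if some $x\pm b$ has to be reduced modulo
$\ell$; there are $O(N/\ell)$ such sites. The symbols $\partial$ and $\Delta$
denote the gradient and the Laplacian on the configuration space $\RR^{nN}$.
For $f\in\CC^{nN}$ we put $q(f)=\sum_xf(x)\cdot q(x)$, and likewise $p(f)$ and
$\partial_f$. Functions of the crystal momentum
$k\in(2\pi/\ell)\ZZ^d\cap(-\pi,\pi]^d$ are identified with Fourier multipliers
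on $\CC^{nN}$, and $\Pi_s$ is the projection onto the momenta $|k|\le s$.

\medskip\noindent\textbf{Definition:} An \emph{interaction} is a smooth function
$W:\MM\to[0,\infty)$ with polynomially bounded derivatives such that, for some
$m\ge2$ and $0<\lambda\le\lambda'$,
\begin{equation}\label{e2.1}
\lambda\sum_b(1+|r_b|)^{m-2}|v_b|^2\le v\cdot W''(r)\,v\le
\lambda'\sum_b(1+|r_b|)^{m-2}|v_b|^2\,,\quad r,v\in\MM\,.
\end{equation}
For $1/\ell\le\varpi\le1$ we consider on $L^2(\RR^{nN})$ the Hamiltonian
\begin{equation}\label{e2.2}
H=-\tfrac12\Delta+V\,,\qquad
V(q)=\sum_{x\in\Lambda}W(\nabla q(x))+\tfrac12\varpi^2|\Pi_\varpi q|^2\,.
\end{equation}
The \emph{crystal} is the system with $\varpi=1/\ell$.

\medskip
In the crystal, the last term in \eqref{e2.2} acts only on the center of mass,
which decouples. It makes the spectrum discrete and does not affect
thermodynamic densities. Larger values of $\varpi$ serve as an auxiliary device
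in Sec.~6.

Examples with $n=1$ are the Fermi--Pasta--Ulam interactions
$\sum_b(r_b^2/2+\alpha r_b^3/3+\gamma r_b^4/4)$ with $\alpha^2<3\gamma$.
Examples with $n=d$ are the central forces given by
$\sum_b(|b+r_b|^2+\gamma|b+r_b|^4)$, $\gamma>0$. The case $m=2$ includes
many-body forces, as well as harmonic springs perturbed by smooth bounded
potentials which preserve uniform convexity. If $W$ is an interaction, so is
$W(F+\cdot)$ for $F\in\MM$; it describes the crystal under the strain $F$.

Constants $c,C>0$ depend only on $d,n,\cB,W$, unless a subscript indicates
otherwise. Condition \eqref{e2.1} implies $c|r|^m-C\le W(r)\le C(1+|r|^m)$ and
\begin{equation}\label{e2.3}
\tfrac12W(r)+\tfrac12W(r')-W\big(\tfrac12(r+r')\big)\ge c\,|r-r'|^m\,.
\end{equation}
We put $\nu(k)\doteq(\lambda\sum_b|e^{ik\cdot b}-1|^2)^{1/2}$, which is an even
and subadditive function, and $\omega_0\doteq(\nu^2+\varpi^2\Pi_\varpi)^{1/2}$.
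Then
\begin{equation}\label{e2.4}
V''\ge\omega_0^2\,,\qquad\omega_0(k)\ge c\max(|k|,\varpi)\,,\qquad
\tr e^{-t\omega_0}\le CNt^{-d}\quad(t>0)\,.
\end{equation}

The operator $H$ has a unique positive normalized ground state $\Psi$. Its
energy satisfies $0\le E_0\le CN$, as a Gaussian trial function shows. We write
$\Psi=\Psi(0)e^{-\Phi}$, $d\mu=\Psi^2dq$ and $R\doteq\Phi''$. The
Schr\"odinger equation and its second derivative read
\begin{equation}\label{e2.5}
\tfrac12\Delta\Phi-\tfrac12|\partial\Phi|^2+V=E_0\,,\qquad\cA R+R^2=V''\,,
\end{equation}
where $\cA\doteq\Psi^{-1}(H-E_0)\Psi=-\frac12\Delta+\partial\Phi\cdot\partial$.
At fixed $\ell$ all derivatives of $\Phi$ are polynomially bounded. This
follows from Harnack's inequality and interior elliptic estimates on balls
about $q$ whose radius is a large negative power of $1+|q|$. These bounds
justify the partial integrations and the applications of It\^o's formula below.

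\begin{lemma}\label{l2.1}
\begin{itemize}
\item[(i)] $R(q)\ge\omega_0$ and
$\frac12\,q\cdot\omega_0q\le\Phi(q)\le q\cdot\partial\Phi(q)$.
\item[(ii)] In the Gibbs state at $0<\beta\le\infty$, the absolute moments of
order $\ge1$ of $q(f)$, $f$ real, are bounded by those in the centered Gaussian
measure with covariance $(2\omega_0)^{-1}\coth(\beta\omega_0/2)$.
\item[(iii)] The expectation values in any normal state satisfy
$\langle\Phi\rangle^2\le8\,\langle|q|^2\rangle\langle H\rangle$. Moreover,
$\int\Phi\,d\mu\le nN/2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We follow \cite[Sec.~6]{BrLi}. The function
$V_1=V-\frac12q\cdot\omega_0^2q$ is convex. It is minimal at constant
configurations, by averaging over lattice translations. After conjugation with
its ground state, the semigroup of the harmonic part acts, up to a factor, by
$h\mapsto\EE\,h(e^{-t\omega_0}\,\cdot+X_t)$ with Gaussian $X_t$. This map
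preserves log-concavity by Pr\'ekopa's theorem, and so does multiplication by
$e^{-tV_1}$. By Trotter's formula and the limit $t\to\infty$, the function
$\Psi\,e^{q\cdot\omega_0q/2}$ is log-concave, so $R\ge\omega_0$. The minimizer
of $\Phi$ is unique and hence invariant under lattice translations. It is $0$,
since the center of mass is an independent harmonic oscillator. The bounds on
$\Phi$ follow.

(ii) The distribution of $q$ is the stated Gaussian measure times a log-concave
function. For $\beta=\infty$ this is part (i); for finite $\beta$ it follows
from the Feynman--Kac formula relative to the harmonic part and Pr\'ekopa's
theorem. The mean vanishes by the symmetries just used. Now
\cite[Thm.~5.1]{BrLi} states that a log-concave factor does not increase the
centered absolute moments of order $\ge1$ of linear functions.

(iii) For $\psi$ in the form domain of $H$, both $\|\partial\psi\|^2$ and
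$\|(\partial+\partial\Phi)\psi\|^2=2\langle\psi,(H-E_0)\psi\rangle$ are at most
$2\langle\psi,H\psi\rangle$. Hence
$\langle|\partial\Phi|^2\rangle\le8\langle H\rangle$, and one applies (i) and
the Schwarz inequality. Finally, $\int q\cdot\partial\Phi\,d\mu=nN/2$ by
partial integration.
\end{proof}

Let $B_t(x)$, $t\in\RR$, $x\in\ZZ^d$, be independent standard Brownian motions
in $\RR^n$. The probability space is generated by their increments, and $\cF_t$
is generated by the increments before time $t$. The \emph{ground state
diffusion} is the solution of
\begin{equation}\label{e2.6}
dq_t=-\partial\Phi(q_t)\,dt+dB_t\qquad\text{on }\Lambda\,.
\end{equation}
It has generator $-\cA$ and invariant measure $\mu$. By Lemma~\ref{l2.1}(i) its
moments are bounded in time, and solutions driven by the same noise approach
each other exponentially fast. So there is a stationary solution which is a
function of the past noise. The linearized flow along a solution is given by
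$$
\tfrac{d}{dt}M(t,s)=-R(q_t)M(t,s)\,,\qquad M(s,s)=1\,,
$$
and $\|M(t,s)\|\le e^{-c\varpi(t-s)}$ for $t\ge s$.

\begin{lemma}\label{l2.2}
\begin{itemize}
\item[(i)] Let $dq_t=u_t\,dt+dB_t$ be any adapted process on $\Lambda$ such
that $\EE|u_t|^2$ and all moments of $q_t$ are bounded in time. Then
\begin{align*}
I_\tau(q)&\doteq\EE\Big[\int_0^\tau\!\big(\tfrac12|u_t|^2+V(q_t)-E_0\big)dt+\Phi(q_\tau)\Big]\\
&=\EE\,\Phi(q_0)+\tfrac12\,\EE\int_0^\tau\!|u_t+\partial\Phi(q_t)|^2dt\,.
\end{align*}
\item[(ii)] Let $q_t$ solve \eqref{e2.6} with deterministic initial value $q$,
and let $v_t=M(t,0)v_0$ with $v_0\in\CC^{nN}$. Let $w_t$ be bounded, adapted
and absolutely continuous, with $w_0$ deterministic and $\EE|\dot w_t|^2$
bounded. Then
$$
\langle w_0,R(q)v_0\rangle=\EE\int_0^\infty\!\big(\langle\dot w_t,\dot v_t\rangle
+\langle w_t,V''(q_t)v_t\rangle\big)\,dt\,.
$$
\end{itemize}
\end{lemma}
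\begin{proof}
For (i), apply It\^o's formula to $\Phi(q_t)$ and eliminate $\Delta\Phi$ by
\eqref{e2.5}. For (ii), the second equation in \eqref{e2.5} shows that the
drift of $\langle w_t,R(q_t)v_t\rangle$ is
$$
\langle\dot w,Rv\rangle+\langle w,(R^2-V'')v\rangle-\langle w,R^2v\rangle
=-\langle\dot w,\dot v\rangle-\langle w,V''v\rangle\,.
$$
There is no contribution from $t=\infty$, since $v_t$ decays exponentially.
\end{proof}

\section{Elastic constants}

In this section we express the ground state energy density by a convex
variational problem for functions of the noise on the infinite lattice. Its
second variation yields the elastic constants.

The translations of the noise in time and space act by a unitary group
$U_{t,x}$ on square integrable random variables. We write $X(t,x)=U_{t,x}X$ and
$\nabla_bX=U_{0,b}X-X$. If $X$ is in the domain of the generator of time
translations, $\dot X$ denotes its derivative and $DX\doteq(\dot X,\nabla X)$;
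the process $X(t,x)$ then has absolutely continuous paths. Elements of the real
space $L^2\doteq L^2(\PP;\RR^n\oplus\MM)$ are split into temporal and spatial
parts, $g=(g^{\rm t},g^{\rm s})$, and $G\in\MM$ is identified with the constant
$(0,G)$.

\medskip\noindent\textbf{Definition:} $\cD$ is the space of bounded,
$\cF_0$-measurable, $\RR^n$-valued random variables in the domain of $D$, and
$\cG\subset L^2$ is the closure of $D\cD$.

\medskip
The elements of $\cG$ have mean zero. By averaging over the past, $\cD$ is
dense in $L^2(\cF_0;\RR^n)$. By truncation, $D\chi\in\cG$ also for unbounded
$\cF_0$-measurable $\chi$ in the domain of $D$. The following approximation is
needed because $W''$ may be unbounded.

\begin{lemma}\label{l3.1}
For $g\in\cG$ there are $\chi_L\in\cD$ such that $D\chi_L\to g$ in $L^2$ as
$L\to\infty$ and $|\nabla_b\chi_L|\le|g^{\rm s}_b|+C_g$ for all $b\in\cB$.
\end{lemma}
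\begin{proof}
Let $S_L$ be the average of the $U_{0,x}$ with weights proportional to
$e^{-|x|/L}$, and let $A_L=S_L\int_0^\infty L^{-1}e^{-s/L}U_{-s,0}\,ds$. Both
operators converge strongly to $\EE$, by independence of the noise at different
sites. For $\chi\in\cD$ one has $\|(1-A_L)\chi\|_2\le CL\|D\chi\|_2$. So the
maps $D\chi\mapsto L^{-1}(1-A_L)\chi$ extend to uniformly bounded maps on
$\cG$, which converge strongly to $0$. Since $D$ is closed, we obtain
$\cF_0$-measurable variables $X_L$ with $DX_L=g-A_Lg$ and $X_L/L\to0$ in $L^2$.

Put $h_L=A_L|g|$. Then $|A_Lg|\le h_L$ and
$e^{-|b|/L}h_L\le U_{0,b}h_L\le e^{|b|/L}h_L$. In $L^2$ one has $h_L\to\EE|g|$
and $L\dot h_L=S_L|g|-h_L\to0$. Let $0\le\vartheta\le1$ be smooth, of compact
support and equal to $1$ on $[0,\EE|g|+1]$. Let $\Theta:\RR^n\to\RR^n$ be
smooth, bounded, $1$-Lipschitz and the identity on the unit ball. We define
$$
\chi_L\doteq\vartheta(h_L)\,L\,\Theta(X_L/L)\in\cD\,.
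$$
Since $|\nabla_b\vartheta(h_L)|\le C_g/L$, the product rule gives
$$
|\nabla_b\chi_L|\le|g^{\rm s}_b|+C_g\,,\qquad
|\dot\chi_L|\le|g^{\rm t}|+C_g(1+L|\dot h_L|)\,.
$$
On an event whose probability tends to $1$ one has $D\chi_L=g-A_Lg$. Thus
$D\chi_L\to g$ in probability and, by the preceding bounds, in $L^2$.
\end{proof}

Let $\xi\doteq\int_{-\infty}^0e^s\,dB_s(0)$, so that
$d\xi(t,x)=-\xi(t,x)\,dt+dB_t(x)$. For $F\in\MM$ we put
$$
J_F(g)\doteq\EE\big[\tfrac12|g^{\rm t}-\xi|^2+W(F+\nabla\xi+g^{\rm s})\big]\,,
\qquad\se(F)\doteq\min_{g\in\cG}J_F(g)\,.
$$
The functional $J_F$ is lower semicontinuous and uniformly convex, so it has a
unique minimizer. The function $\se$ is convex. Let $g_*$ be the minimizer for
$F=0$ and let $\rho\doteq\nabla\xi+g_*^{\rm s}\in L^m$. The next lemma shows
that the strain of the ground state diffusion relaxes to the stationary field
$\rho(t,x)$, whatever its initial value.

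\begin{lemma}\label{l3.2}
\begin{itemize}
\item[(i)] For the crystal with interaction $W(F+\cdot)$ one has
$\lim_{\ell\to\infty}E_0/N=\se(F)$.
\item[(ii)] For $\delta>0$ there is $\varpi_\delta>0$ such that, for
$1/\ell\le\varpi\le\varpi_\delta$, any $\tau>0$ and any initial value $q$, the
solution of \eqref{e2.6} satisfies
$$
\EE\int_0^\tau\sum_{x\in\Lambda}|\nabla q_t(x)-\rho(t,x)|^m\,dt
\le\delta N\tau+C_\delta\big(N+\Phi(q)\big)\,.
$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume $F=0$. For $\chi\in\cD$ consider the process
$\hat q_t(x)=\xi(t,x)+\chi(t,x)$, $x\in\Lambda$. It is stationary in time and
has drift $\hat u=\dot\chi-\xi$. By Lemma~\ref{l2.2}(i),
\begin{equation}\label{e3.1}
\gamma\doteq\tfrac12\,\EE|\hat u_0+\partial\Phi(\hat q_0)|^2
=\EE\big[\tfrac12|\hat u_0|^2+V(\hat q_0)\big]-E_0
\le NJ_0(D\chi)-E_0+C_\chi N\varpi\,,
\end{equation}
where the last term accounts for the boundary sites and the binding term in
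\eqref{e2.2}. By Lemma~\ref{l3.1} and dominated convergence we can choose
$\chi$ such that $\|\dot\chi-g_*^{\rm t}\|_2$ and
$\|\nabla\chi-g_*^{\rm s}\|_m$, and hence $J_0(D\chi)-\se(0)$, are as small as
we like. Since $\gamma\ge0$, this gives $\limsup E_0/N\le\se(0)$.

Conversely, let $q_t$ be the stationary solution of \eqref{e2.6}, and define
$\chi$ by $\xi+\chi=N^{-1}\sum_{y\in\Lambda}U_{0,-y}\,q_0(y)$. This variable
is $\cF_0$-measurable and lies in the domain of $D$, with
$$
\dot\chi-\xi=-N^{-1}\sum_yU_{0,-y}\,\partial\Phi(q_0)(y)\,,\qquad
\nabla(\xi+\chi)=N^{-1}\sum_yU_{0,-y}\,\nabla q_0(y)+X\,.
$$
Here $NX$ is a sum of $O(N/\ell)$ translates of variables $\pm q_0(y)$.
Lemma~\ref{l2.1}(ii) gives $\|q_0(y)\|_m\le C\ell^{1/2}$, so $\|X\|_m\to0$. By
Jensen's inequality,
$$
J_0\big(D\chi-(0,X)\big)\le N^{-1}\!\int\big(\tfrac12|\partial\Phi|^2+V\big)\,d\mu=E_0/N\,.
$$
The map $r\mapsto\EE\,W(r)$ is Lipschitz on bounded subsets of $L^m$. Hence
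$\se(0)\le J_0(D\chi)\le E_0/N+o(1)$.

(ii) Let $\hat q$ be as in \eqref{e3.1}. That relation implies
$\EE|\partial\Phi(\hat q_0)|^2\le C_\chi N$, so
$\EE\,\Phi(\hat q_0)\le C_\chi N$ by Lemma~\ref{l2.1}(i). Thus
$I_\tau(\hat q)\le\gamma\tau+C_\chi N$. On the solution of \eqref{e2.6} the
functional $I_\tau$ has the value $\Phi(q)$, and on the arithmetic mean of the
two processes it is non-negative. All terms in its definition are convex, so
\eqref{e2.3} gives
$$
c\;\EE\int_0^\tau\sum_x|\nabla q_t(x)-\nabla\hat q_t(x)|^m\,dt
\le\Phi(q)+\gamma\tau+C_\chi N\,.
$$
Moreover, $\EE\sum_x|\nabla\hat q_t(x)-\rho(t,x)|^m\le
N\|\nabla\chi-g_*^{\rm s}\|_m^m+C_\chi N/\ell$. Since $E_0$ increases with
$\varpi$, part (i) shows that $\gamma/N$ becomes arbitrarily small if we first
choose $\chi$ as above and then $\varpi_\delta$ small.
\end{proof}

We turn to the second variation. Let $\sa(r)\doteq1\oplus W''(r)$, acting on
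$\RR^n\oplus\MM$. Let $\cK_+\subset L^2\subset\cK_-$ be the Hilbert spaces with
norms $\|g\|_\pm^2=\EE[g\cdot\sa(\rho)^{\pm1}g]$. They are dual to each other
under the pairing of $L^2$, and $\cK_+$ contains the constants. The symmetric
operator $\sC$ on $\MM$ is defined by
\begin{equation}\label{e3.2}
G\cdot\sC G\doteq\min_{g\in\cG\cap\cK_+}\|G+g\|_+^2\,.
\end{equation}
Jensen's inequality gives $\sC\ge\lambda$. We denote by $\cG^\perp$ the
orthogonal complement of $\cG$ in $L^2$.

\begin{lemma}\label{l3.3}
Let $g$ be the minimizer in \eqref{e3.2} and let $\eps>0$. There are
$\phi\in\cD$ and $j\in\cG^\perp$ with
$$
\|g-D\phi\|_+\le\eps\,,\qquad\|\sa(\rho)(G+g)-\sC G-j\|_-\le\eps\,.
$$
One can choose $j$ with mean zero and in the domain of $D$. Then
$D^*j\doteq-\frac{d}{dt}j^{\rm t}+\sum_b\nabla_b^*j^{\rm s}_b$ is orthogonal to
$L^2(\cF_0;\RR^n)$.
\end{lemma}
\begin{proof}
The existence of $\phi$ follows from Lemma~\ref{l3.1}, condition \eqref{e2.1}
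and dominated convergence. The flux $\sa(\rho)(G+g)\in\cK_-$ annihilates
$\cG\cap\cK_+$, which is the annihilator of $\cG^\perp$ in $\cK_+$. So the flux
lies in the closure of $\cG^\perp$ in $\cK_-$. Its mean is $\sC G$, by
polarization of \eqref{e3.2} and $\EE g^{\rm t}=0$. The mean is continuous on
$\cK_-$ and the constants belong to $\cG^\perp$, so we find $j$ with mean zero.
Since $U_{-s,0}\cD\subset\cD$ for $s\ge0$, the space $\cG^\perp$ is stable
under $U_{s,0}$. An average of $j$ over a short interval of future times
therefore lies in $\cG^\perp$ and in the domain of $D$. Finally,
$\EE[D^*j\cdot\chi]=\EE[j\cdot D\chi]=0$ for all $\chi\in\cD$.
\end{proof}

\begin{proposition}\label{p3.4}
The ground state energy density $\se(F)$ of the strained crystal is twice
differentiable on $\MM$, and $\se''(0)=\sC\ge\lambda$.
\end{proposition}
\begin{proof}
We write the competitors for $\se(sG)$ as $g_*+sh$, where $h\in\cG$ and
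$h^{\rm s}\in L^m$. Taylor's formula and the Euler--Lagrange equation for $g_*$
give
\begin{equation}\label{e3.3}
2s^{-2}\big(\se(sG)-\se(0)-s\,G\cdot\EE W'(\rho)\big)
=\min_h\EE\big[(G+h)\cdot\sa_{s,h}(G+h)\big]\,,
\end{equation}
with $\sa_{s,h}=2\int_0^1(1-t)\,\sa\big(\rho+ts(G+h^{\rm s})\big)\,dt$. Take
$\phi$ and $j$ from Lemma~\ref{l3.3}. Inserting $h=D\phi$, the upper limit of
\eqref{e3.3} for $s\to0$ is at most $\|G+D\phi\|_+^2$, by dominated
convergence. In particular, the minimizers $h$ stay bounded in $L^2$. For them,
$\sa_{s,h}^{-1}$ converges boundedly and in probability to $\sa(\rho)^{-1}$.
Put $y=\sC G+j$. Since $\EE[(G+h)\cdot y]=G\cdot\sC G$, we have
$$
\EE\big[(G+h)\cdot\sa_{s,h}(G+h)\big]\ge2\,G\cdot\sC G-\EE\big[y\cdot\sa_{s,h}^{-1}y\big]
\ \longrightarrow\ 2\,G\cdot\sC G-\|y\|_-^2\,.
$$
Both bounds tend to $G\cdot\sC G$ for $\eps\to0$, so this is the limit of
\eqref{e3.3}. The argument applies at every strain, so the convex function
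$\se$ is differentiable. The left hand side of \eqref{e3.3} is convex in $G$.
Pointwise convergence of differentiable convex functions to a differentiable
limit implies locally uniform convergence of the gradients. Hence $\se'$ is
differentiable at $0$ with derivative $\sC$, and likewise at any other point.
\end{proof}

\section{Ground states}

We now relate the elastic constants to the ground state wave function and to
the low lying spectrum.

\medskip\noindent\textbf{Definition:} For $k\in\RR^d$ the \emph{acoustic
frequency matrix} $\omega(k)\ge0$ is the real symmetric $n\times n$ matrix
given by
$$
z\cdot\omega(k)^2z=G\cdot\sC G\,,\qquad G_b=(k\cdot b)\,z\,,\quad z\in\RR^n\,.
$$
For unit vectors $u$, the eigenvalues $c_i(u)$ of $\omega(u)$ are the
\emph{velocities of sound}.

\medskip
The function $\omega$ is even, homogeneous of degree one and smooth for
$k\neq0$, and $c|k|\le\omega(k)\le C|k|$. For a harmonic crystal, $R$ is the
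square root of the matrix of force constants. The next lemma shows that in the
anharmonic case $R(q)$ acts on long waves like $\omega$. It holds for each
configuration $q$ separately, so we can use it later at positive temperatures.

\begin{lemma}\label{l4.1}
For $\eps>0$ there is $\varpi_\eps>0$ with the following property. Let
$1/\ell\le\varpi\le\varpi_\eps$, let $k$ be a crystal momentum with
$|k|>\varpi$ and $|k|\ge\ell^{-1/3}$, and let $f(x)=e^{ik\cdot x}z$ with a unit
vector $z\in\CC^n$. Then, for all $q\in\RR^{nN}$,
$$
\big|(R(q)+|k|)^{-1/2}\big(R(q)-\omega(k)\big)f\big|^2
\le\eps N|k|+C_\eps|k|^2\big(N+\Phi(q)\big)\,.
$$
\end{lemma}
\begin{proof}
We call a quantity \emph{negligible} if its squared modulus is at most
$C\eps N|k|+C_\eps|k|^2(N+\Phi(q))$. It suffices to show that
$\langle(R(q)-\omega(k))f,v_0\rangle$ is negligible whenever
$\langle v_0,(R(q)+|k|)v_0\rangle=1$. Let $q_t,v_t$ be as in
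Lemma~\ref{l2.2}(ii). We abbreviate $\sa=\sa(\nabla q_t(x))$,
$Dv=(\dot v,\nabla v)$ and $\iint=\EE\int_0^\infty dt\sum_{x\in\Lambda}$. The
contractivity of $M$ and Lemma~\ref{l2.2}(ii) with $w=v$ give
\begin{equation}\label{e4.1}
|v_t|\le|k|^{-1/2}\,,\qquad\iint|\sa^{1/2}Dv|^2\le1\,.
\end{equation}

Let $\theta_t(x)=e^{ik\cdot x}e^{-t\omega(k)}z$. Its time derivatives and
lattice differences of total order $i\le3$ are bounded by $C|k|^ie^{-c|k|t}$.
We expand $\nabla\theta=\sum_\alpha\theta^\alpha G_\alpha$ in an orthonormal
basis of $\MM$. By Lemma~\ref{l3.3} we can choose $\phi_\alpha,j_\alpha$ such
that
$$
\Xi(r)\doteq\sum_\alpha\big|\sa(r)^{1/2}(G_\alpha+D\phi_\alpha)
-\sa(r)^{-1/2}(\sC G_\alpha+j_\alpha)\big|^2
$$
satisfies $\EE\,\Xi(\rho)\le\eps$. Since the $\nabla\phi_\alpha$ are bounded,
$\Xi(r)$ is at most $C_\eps(1+|r|)^{m-2}$ plus a fixed integrable variable. So
$r\mapsto\EE\,\Xi(r)$ is continuous on $L^m$ and grows at most like
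$\|r\|_m^m$. Consequently,
\begin{equation}\label{e4.2}
\EE\,\Xi(r)\le2\eps+C_\eps\,\EE|r-\rho|^m\qquad\text{for all }r\in L^m\,.
\end{equation}
We introduce a trial path $w$, with $w_0=f$, and a trial flux $y$ by
$$
w=\theta+\min(t,1)\sum_\alpha\theta^\alpha\phi_\alpha(t,x)\,,\qquad
y=(\dot\theta,\sC\nabla\theta)+\sum_\alpha\theta^\alpha j_\alpha(t,x)\,.
$$

\emph{Step 1: $\langle f,R(q)v_0\rangle-\iint\bar y\cdot Dv$ is negligible.}
By Lemma~\ref{l2.2}(ii) and $\Pi_\varpi\theta=0$, this difference equals
$$
\iint\overline{(\sa Dw-y)}\cdot Dv
+\varpi^2\,\EE\int_0^\infty\langle w_t-\theta_t,\Pi_\varpi v_t\rangle\,dt\,.
$$
The last term is at most $C_\eps N^{1/2}|k|^{3/2}$, since $\varpi<|k|$. By
\eqref{e4.1}, the square of the first term is at most $\iint Z^2$, where
$Z=|\sa^{1/2}Dw-\sa^{-1/2}y|$. For $t\ge1$ and away from the boundary sites,
$$
Dw=(\dot\theta,0)+\sum_\alpha\theta^\alpha\big(G_\alpha+D\phi_\alpha(t,x)\big)
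$$
up to an error bounded by $C_\eps|k|^2e^{-c|k|t}$. Let
$h(t,x)=\EE|\nabla q_t(x)-\rho(t,x)|^m$. The translate of \eqref{e4.2} to the
point $(t,x)$ yields there
$$
\EE Z^2\le|k|^2e^{-2c|k|t}\big(C\eps+C_\eps|k|^2+C_\eps h(t,x)\big)\,.
$$
For $t\le1$ and at boundary sites, the same bound holds with an additional
summand $C_\eps$ in the bracket, because $|\nabla w|\le C_\eps|k|e^{-c|k|t}$
everywhere. This summand contributes at most $C_\eps N(|k|^2+|k|/\ell)$.
Lemma~\ref{l3.2}(ii) and a partial integration in time give
$$
\int_0^\infty e^{-2c|k|t}\sum_xh(t,x)\,dt\le C\delta N/|k|+C_\delta\big(N+\Phi(q)\big)\,.
$$
We choose $\delta=\eps/C_\eps$, with the constant in front of $h$, and let$\varpi_\eps$ be the corresponding threshold in that lemma. This proves the
claim.

\emph{Step 2: the deterministic part of $y$.} By partial integration it
contributes to $\iint\bar y\cdot Dv$ the amount
$$
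\langle\omega(k)f,v_0\rangle
+\EE\int_0^\infty\langle-\ddot\theta_t+\nabla^*\sC\nabla\theta_t,v_t\rangle\,dt\,.
$$
The symbol of $\nabla^*\sC\nabla$ is $\omega(k)^2+O(|k|^3)$, so the integral is
at most $CN^{1/2}|k|^{3/2}$.

\emph{Step 3: the random part of $y$.} Put $u=\bar\theta^\alpha v$. By the
product rule, $\iint\bar\theta^\alpha j_\alpha\cdot Dv$ is the sum of
$\iint j_\alpha\cdot Du$ and of finitely many terms
\begin{equation}\label{e4.3}
\iint X(t,x)\,\vartheta_t(x)\,\tilde v_t(x)\,.
\end{equation}
Here $X$ is a component of $j_\alpha$, $\vartheta$ is a component of
$-D\bar\theta^\alpha$, and $\tilde v$ is a component of $v$, possibly translated
by a bond.

In $\iint j_\alpha\cdot Du$ we integrate by parts. The term at $t=0$ vanishes,
because $u_0$ is deterministic and $\EE j_\alpha=0$. The term
$\iint D^*j_\alpha\cdot u$ vanishes by Lemma~\ref{l3.3}, because $u$ is
adapted. What remains comes from the boundary sites. By \eqref{e4.1} it is at
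most $C_\eps(N/\ell)^{1/2}|k|^{-1/2}$, which is negligible since
$\ell|k|^3\ge1$.

In \eqref{e4.3} the variable $X$ has mean zero. By the mean ergodic theorem for
the translation by a unit vector $b$, we can write $X=\nabla_b^*X_1+X_2$ with
$\EE X_2^2\le\eps$. The contribution of $X_2$ is at most $C(\eps N|k|)^{1/2}$.
In that of $X_1$ we sum by parts, so that the difference falls on $\vartheta$
or on $\tilde v$. By \eqref{e4.1} both terms are at most
$C_\eps N^{1/2}|k|^{3/2}$, and the boundary sites are negligible as before. The
three steps together prove the lemma.
\end{proof}

The lattice translations act on $L^2(\mu)$, where their characters define the
crystal momentum. On the space $L^2(\mu)\otimes\CC^{nN}$ of vector fields they
act on both factors and commute with $R$. The gradient $\partial$ intertwines
the two actions. We combine this with the intertwining relation
$\partial\cA=(\cA+R)\partial$ of Helffer and Sj\"ostrand \cite{HeSj}.

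\begin{lemma}\label{l4.2}
On the subspace of crystal momentum $k$ one has $H-E_0\ge\nu(k)$. If $X$ lies
in the form domain of $\cA$ and has momentum $k\neq0$, then
$$
\int|X|^2d\mu\le\int\big\langle\partial X,(R+\nu(k))^{-1}\partial X\big\rangle\,d\mu\,.
$$
\end{lemma}
\begin{proof}
The operator $\cA+R$ is essentially selfadjoint on smooth vector fields of
compact support. So if $X$ is an eigenfunction of $\cA$ with eigenvalue $E>0$,
then $\partial X$ is an eigenvector of $\cA+R$ with the same eigenvalue, and
$\|\partial X\|^2=2E\|X\|^2$. Let $E(k)$ be the lowest eigenvalue of $\cA$ at
momentum $k$. On vector fields of total momentum $k$,
\begin{equation}\label{e4.4}
\cA+R\ge\cA\otimes1+1\otimes\omega_0\ge\min_{k'}\big(E(k-k')+\omega_0(k')\big)\,.
\end{equation}
Hence for each $k\neq0$ there is $k'$ with
$E(k)\ge E(k-k')+\omega_0(k')>E(k-k')$. We order the finitely many momenta by
the value of $E(k)$. Starting from $E(0)=0$, induction and the subadditivity of
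$\nu$ give $E(k)\ge\nu(k)$.

Now \eqref{e4.4} shows that $\cA+R\ge\nu(k)$ at total momentum $k$, and
therefore $\cA+R\ge\frac12(R+\nu(k))$. An expansion in eigenfunctions gives
$\|X\|^2=\frac12\langle\partial X,(\cA+R)^{-1}\partial X\rangle$, and the second
statement follows.
\end{proof}

The main result of this section says that Landau's condition of a positive
critical velocity holds uniformly in the volume, and that Feynman's one-phonon
states \cite{Fe} become exact at long wavelengths.

\begin{theorem}\label{t4.3}
Let $H$ be the Hamiltonian of the crystal with any interaction $W$.
\begin{itemize}
\item[(i)] Every eigenvalue of $H-E_0$ at crystal momentum $k$ is at least
$\nu(k)\ge c|k|$.
\item[(ii)] For $\eps>0$ there is $k_\eps>0$ such that, for
$\ell^{-1/3}\le|k|\le k_\eps$ and $f(x)=e^{ik\cdot x}z$,
\begin{equation}\label{e4.5}
\big\|(H-E_0)\,q(f)\Psi-q(\omega f)\Psi\big\|\le\eps|k|\,\|q(f)\Psi\|\,.
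\end{equation}
Thus, if $z$ is an eigenvector of $\omega(k)$, the energy distribution of the
state $q(f)\Psi$ is concentrated at the corresponding eigenvalue, with width
$o(|k|)$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is contained in Lemma~\ref{l4.2}. For (ii) let $|z|=1$. Since
$\cA\,q(f)=\partial_f\Phi$, the vector on the left of \eqref{e4.5} is $X\Psi$
with $X=\partial_f\Phi-q(\omega f)$. Its gradient is
$\partial X=(R-\omega(k))f$. Lemmas \ref{l4.2}, \ref{l4.1} and \ref{l2.1}(iii)
give $\|X\Psi\|^2\le\delta N|k|$ for any prescribed $\delta>0$, once $|k|$ is
small enough. Moreover,
$$
N/2=\langle q(f)\Psi,(H-E_0)\,q(f)\Psi\rangle
\le C|k|\,\|q(f)\Psi\|^2+\|X\Psi\|\,\|q(f)\Psi\|\,.
$$
This implies $\|q(f)\Psi\|^2\ge cN/|k|$, and \eqref{e4.5} follows.
\end{proof}

\section{Dynamics}

In this section we show that the ground state and the time evolution of the
crystal tend on large scales to those of a free field.

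Let $\cS$ be the space of Schwartz functions $\RR^d\to\RR^n$ whose Fourier
transforms have compact support in $\RR^d\setminus\{0\}$. Its complexification
$\cS_\CC$ carries the bilinear form $(f,g)=\int f\cdot g$. A subset of
$\cS_\CC$ is called bounded if it is bounded in Schwartz space and the Fourier
transforms are supported in a common compact subset of $\RR^d\setminus\{0\}$.

\medskip\noindent\textbf{Definition:} The \emph{phonon algebra} is the resolvent
algebra \cite{BuGr} generated by the operators
$A(s,g,h)=(is+Q(g)+P(h))^{-1}$, where $s\in\RR\setminus\{0\}$, $g,h\in\cS$ and
$[Q(g),P(h)]=i(g,h)$. Its dynamics $\alpha_\RR$ is induced by the equations of
linear elasticity, $\dot Q=P$, $\dot P=-\omega^2Q$. Its vacuum $\varphi_0$ is
the quasifree ground state, in which $Q$ has covariance $(2\omega)^{-1}$.

\medskip
On the lattice we put, for a scale parameter $\eta>0$,
$$
f_\eta(x)=\eta^{d/2}\sum_{y\in\ell\ZZ^d}f(\eta(x+y))\,,\qquad
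Q_\eta(f)=\eta^{1/2}q(f_\eta)\,,\qquad P_\eta(f)=\eta^{-1/2}p(f_\eta)\,,
$$
and we denote the corresponding resolvents by $A_\eta(s,g,h)$. For numbers and
vectors, $X\approx Y$ means
$\lim_{\eta\to0}\limsup_{\ell\to\infty}\|X-Y\|=0$. By Poisson summation,
$(\omega f)_\eta=\eta^{-1}\omega f_\eta$ for small $\eta$, and
$\sum_xf_\eta(x)\cdot g_\eta(x)\approx(f,g)$. The counterparts of coherent
states are the vectors
$$
\psi(f)\doteq\exp\big(Q_\eta(f)-\tfrac14(f,\omega^{-1}f)\big)\Psi\,,\qquad f\in\cS_\CC\,,
$$
which are Schwartz functions of $q$.

\begin{lemma}\label{l5.1}
Uniformly for $f,h$ in bounded subsets of $\cS_\CC$ one has
\begin{align}
iP_\eta(h)\,\psi(f)&\approx\big((h,f)-Q_\eta(\omega h)\big)\psi(f)\,,\label{e5.1}\\
\eta^{-1}(H-E_0)\,\psi(f)&\approx\big(Q_\eta(\omega f)-\tfrac12(f,f)\big)\psi(f)\,.\label{e5.2}
\end{align}
\end{lemma}
\begin{proof}
By Lemma~\ref{l2.1}(ii), the functions $Q_\eta(f)$ and $\psi(f)/\Psi$ stay
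bounded in every $L^j(\mu)$, $j<\infty$. Carrying out the differentiations, we
see that both statements follow from $X\psi(f)\approx0$, where
$X=\eta^{-1/2}\partial_{h_\eta}\Phi-Q_\eta(\omega h)$. By H\"older's inequality
it suffices to show that $X$ tends to $0$ in $L^2(\mu)$ and stays bounded in
$L^4(\mu)$.

We decompose $h_\eta$ into plane waves. Their momenta are of order $\eta$, and
different momenta give orthogonal contributions. So \eqref{e4.5} and
Lemma~\ref{l2.1}(ii) imply $X\Psi\approx0$. Next, let $g$ be real with zero
sum. Partial integration gives
$\int(\partial_g\Phi)^4d\mu=\frac32\int(\partial_g\Phi)^2\,g\cdot Rg\,d\mu$,
and \eqref{e2.5} gives $\int R^2d\mu=\int V''d\mu$. Hence
$$
\|\partial_g\Phi\|_{L^4(\mu)}^2\le\tfrac32\,|g|\Big(\int g\cdot V''g\,d\mu\Big)^{1/2}
\le C\,|g|\,|\nabla g|\,.
$$
In the last step we used $\int|\nabla q(x)|^md\mu\le C$, which follows from
$E_0\le CN$ and translation invariance. Applied to the real and imaginary parts
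of $h_\eta$, this is the required bound.
\end{proof}

\begin{theorem}\label{t5.2}
Let $H$ be the Hamiltonian of the crystal with any interaction $W$. For any
finite family of times $t_i$ and resolvents $A^i=A(s_i,g_i,h_i)$,
$$
\lim_{\eta\to0}\,\limsup_{\ell\to\infty}\,\Big|
\Big\langle\Psi,\prod_ie^{it_iH/\eta}A^i_\eta\,e^{-it_iH/\eta}\,\Psi\Big\rangle
-\varphi_0\Big(\prod_i\alpha_{t_i}(A^i)\Big)\Big|=0\,.
$$
\end{theorem}
\begin{proof}
Along a smooth curve $f_s$ in $\cS_\CC$ one has
\begin{equation}\label{e5.3}
\tfrac{d}{ds}\psi(f_s)=\big(Q_\eta(\dot f_s)-\tfrac12(\dot f_s,\omega^{-1}f_s)\big)\psi(f_s)\,.
\end{equation}
Comparing with \eqref{e5.2}, Duhamel's formula gives
$$
e^{-it(H-E_0)/\eta}\,\psi(f)\approx\psi(e^{-it\omega}f)\,.
$$
For $g,h\in\cS$ we put $f_s=f+s(ig-\omega h)$. In the same way, \eqref{e5.1}
and \eqref{e5.3} give
$$
e^{i(Q_\eta(g)+P_\eta(h))}\psi(f)\approx
\exp\Big(\int_0^1\big((h,f_s)+\tfrac12(\dot f_s,\omega^{-1}f_s)\big)ds\Big)\,\psi(f_1)\,.
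$$
Next, we use \eqref{e5.1} on both sides of
$\langle\Psi,P_\eta(h)\psi(f)\rangle=\langle P_\eta(h)\Psi,\psi(f)\rangle$. The
result is
$\langle\Psi,(Q_\eta(\omega h)-\frac12(h,f))\psi(f)\rangle\approx0$, first for
real and then for complex $h$. By \eqref{e5.3} with $f_s=sf$ this implies
$\langle\Psi,\psi(f)\rangle\approx1$.

For the free field, \eqref{e5.1} and \eqref{e5.2} hold with equality, and so do
the three relations just derived. Applying these relations successively to
$\Psi=\psi(0)$, we obtain the statement with Weyl operators in place of the
resolvents. The resolvents are Laplace transforms of Weyl operators, so the
theorem follows from Fatou's lemma and dominated convergence.
\end{proof}

\section{Equilibrium states}

We come to the partition function $Z_\varpi(\beta)\doteq\Tr e^{-\beta(H-E_0)}$.
For the crystal it is denoted by $Z(\beta)$. We put $N_\beta\doteq N\beta^{-d}$;
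this is the order of the number of thermally excited phonons. In this section
$\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace norm and the Hilbert--Schmidt
norm of matrices.

We extend the increments of $B_t$, $0\le t\le\beta$, periodically to all times.
For a fixed noise path, the solution map $\Gamma:q_0\mapsto q_\beta$ of
\eqref{e2.6} is a smooth strict contraction. So there is a unique solution of
period $\beta$. From now on $q_t$ denotes this solution, $M(t,s)$ the
linearized flow along it, and
$$
M\doteq M(\beta,0)\,,\qquad Y\doteq-\log\det(1-M)=\sum_{j\ge1}j^{-1}\tr M^j\,.
$$

\begin{lemma}\label{l6.1}
\begin{itemize}
\item[(i)] $\|M(t,s)\|_1\le\tr e^{-(t-s)\omega_0}$ for $t\ge s$. In
particular, $|\tr M^j|\le Cj^{-d}N_\beta$.
\item[(ii)] $Z_\varpi(\beta)=\EE\,e^Y$. The process $q_t$ is stationary both
under $\PP$ and under $\widetilde\PP\doteq Z_\varpi(\beta)^{-1}e^Y\,\PP$. Under
$\widetilde\PP$, each $q_t$ has the position distribution of the Gibbs state.
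\item[(iii)] $\EE\,Y\le\log Z_\varpi(\beta)\le\widetilde\EE\,Y\le CN_\beta$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The $j$-th exterior power of $M(t,s)$ is generated by the second
quantization of $-R(q_t)\le-\omega_0$. Its norm, the product of the $j$ largest
singular values of $M(t,s)$, is therefore at most the product of the $j$
largest eigenvalues of $e^{-(t-s)\omega_0}$. These inequalities for all $j$
imply the corresponding inequality for the sums \cite[Ch.~II]{Bh}. The bound on
$M^j=M(j\beta,0)$ follows from \eqref{e2.4}.

(ii) The map $1-\Gamma$ is a diffeomorphism, and its Jacobian is bounded below
by a positive deterministic constant. Let $q^z=(1-\Gamma)^{-1}(z)$, so that
$q^0=q_0$. For $h\in C_c(\RR^{nN})$ and a compactly supported approximate delta
function $\delta_\eps$, a change of variables gives
$$
\int dq\,h(q)\,\EE\,\delta_\eps\big(q-\Gamma(q)\big)
=\EE\int dz\,\delta_\eps(z)\,\frac{h(q^z)}{\det(1-\Gamma'(q^z))}\,.
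$$
The variable $\Gamma(q)$ has the jointly continuous density
$\Psi(q)^{-1}e^{-\beta(H-E_0)}(q,q')\,\Psi(q')$. In the limit $\eps\to0$ we
obtain
$$
\int dq\,h(q)\,e^{-\beta(H-E_0)}(q,q)=\EE\big[h(q_0)\,e^Y\big]\,.
$$
Letting $h\nearrow1$ gives the formula for $Z_\varpi$, and the identity also
determines the law of $q_0$ under $\widetilde\PP$. The law of the periodic
noise is invariant under time translations, and $q_t$ is covariant by
uniqueness. The variable $Y$ is invariant, since
$\det(1-M_1M_2)=\det(1-M_2M_1)$. This proves stationarity.

(iii) Apply Jensen's inequality to $Z_\varpi=\EE\,e^Y$ and to
$Z_\varpi^{-1}=\widetilde\EE\,e^{-Y}$. The last bound follows from (i).
\end{proof}

In low dimensions the longest waves have large thermal fluctuations. We
suppress them by choosing
\begin{equation}\label{e6.1}
\varpi=(K\beta)^{-1}\,,\qquad K\ge1\,,\quad\beta\ge1\,,\quad\ell\ge K\beta\,.
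\end{equation}
This choice is understood in the next three lemmas.

\begin{lemma}\label{l6.2}
$|\log Z_\varpi(\beta)-\log Z(\beta)|\le CK^{-d}N_\beta$.
\end{lemma}
\begin{proof}
We interpolate linearly between the two binding terms. The derivatives of the
free energy and of the ground state energy along the interpolation are
expectation values of a non-negative quadratic form in $q$.
Lemma~\ref{l2.1}(ii) holds for the interpolating Hamiltonians, with the same
proof. So both derivatives lie between $0$ and the derivative of the free
energy of the harmonic system with frequencies $\omega_0$. Let $\omega_0'$ be
the function $\omega_0$ for $\varpi=1/\ell$. Integration gives
$$
|\log Z_\varpi-\log Z|\le n\sum_{|k|\le\varpi}
\log\frac{\sinh(\beta\omega_0(k)/2)}{\sinh(\beta\omega_0'(k)/2)}
\le n\sum_{|k|\le\varpi}\log\frac{C\varpi}{\max(|k|,1/\ell)}\le CN\varpi^d\,,
$$
where we used $\beta\varpi\le1$.
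\end{proof}

\begin{lemma}\label{l6.3}
Under both $\PP$ and $\widetilde\PP$, the mean of $\Phi(q_t)$ is at most
$C_KN\beta^{1/2}$.
\end{lemma}
\begin{proof}
Under $\widetilde\PP$ we deal with the Gibbs state. There
$\langle|q|^2\rangle\le C_KN\beta$ by Lemma~\ref{l2.1}(ii) and \eqref{e2.4}.
Since $\log Z_\varpi$ is convex and non-negative, Lemma~\ref{l6.1}(iii) gives
$\frac\beta2\langle H-E_0\rangle\le\log Z_\varpi(\beta/2)\le CN$. So
$\langle H\rangle\le CN$, and Lemma~\ref{l2.1}(iii) yields the claim.

Under $\PP$, let $\xi_t$ be the periodic solution of
$d\xi_t=-\xi_t\,dt+dB_t$ on $\Lambda$. Its components are independent centered
Gaussian variables of variance $\frac12\coth(\beta/2)$. Lemma~\ref{l2.1}(iii),
applied to the Gaussian wave function with this distribution, gives
$\EE\,\Phi(\xi_t)\le CN$. The difference $q_t-\xi_t$ is periodic and has
derivative $\xi_t-\partial\Phi(q_t)$. Using the convexity of $\Phi$ and then
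the periodicity of $|q_t-\xi_t|^2$, we get
\begin{align*}
\int_0^\beta\!\big(\Phi(q_t)-\Phi(\xi_t)\big)\,dt
&\le\int_0^\beta\!(q_t-\xi_t)\cdot\partial\Phi(q_t)\,dt
=\int_0^\beta\!(q_t-\xi_t)\cdot\xi_t\,dt\\
&\le\int_0^\beta\!\big(\tfrac12\Phi(q_t)+\xi_t\cdot\omega_0^{-1}\xi_t\big)\,dt\,,
\end{align*}
where the last step relies on Lemma~\ref{l2.1}(i). By \eqref{e2.4},
$\tr\omega_0^{-1}\le CN\varpi^{-1/2}$. The claim follows by stationarity.
\end{proof}

We can now show that the random matrix $M$ is close to its value for free
phonons.

\begin{lemma}\label{l6.4}
Under both $\PP$ and $\widetilde\PP$, the mean $\langle\,\cdot\,\rangle$
satisfies
$$
\limsup_{\beta\to\infty}\,\limsup_{\ell\to\infty}\;
N_\beta^{-1}\big\langle\|M-e^{-\beta\omega}\|_1\big\rangle\le CK^{-1/2}\,.
$$
\end{lemma}
\begin{proof}
We write $M=M(\beta,\beta/2)\,M(\beta/2,0)$. The two factors have the same law.
Their squared Hilbert--Schmidt norms, and that of $e^{-\beta\omega/2}$, are at
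most $CN_\beta$. So it suffices to prove for
$X\doteq M(\beta/2,0)-e^{-\beta\omega/2}$ that the upper limit of
$N_\beta^{-1}\langle\|X\|_2^2\rangle$ is at most $C/K$. We decompose
$1=\Pi_\varpi+\Pi+\Pi'$ with $\Pi'=1-\Pi_{K/\beta}$, and we abbreviate
$R_s=R(q_s)$.

The projection $\Pi_\varpi$ has rank at most $CK^{-d}N_\beta$, and $\|X\|\le2$.
This settles the lowest momenta.

For the high momenta, $\|\Pi'e^{-\beta\omega/2}\|_2^2\le CN_\beta/K$. Let
$\beta/4\le s\le\beta/2$. By stationarity, $M(\beta/2,0)$ has the law of
$M(s,0)M(0,s-\beta/2)$, whose second factor is a contraction. Since
$R_s\ge c\,(K/\beta)\,\Pi'$, an average over $s$ gives
$$
\big\langle\|\Pi'M(\beta/2,0)\|_2^2\big\rangle
\le\frac CK\Big\langle\int_{\beta/4}^{\beta/2}\!\|R_s^{1/2}M(s,0)\|_2^2\,ds\Big\rangle
\le\frac CK\big\langle\|M(\beta/4,0)\|_2^2\big\rangle\le\frac CK\,N_\beta\,.
$$
Here we used
\begin{equation}\label{e6.2}
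\tfrac{d}{ds}\,M(s,0)^*M(s,0)=-2\,M(s,0)^*R_sM(s,0)\,.
\end{equation}

For the intermediate momenta, Duhamel's formula gives
$\Pi X=-\int_0^{\beta/2}A_sA_s'\,ds$ with
$$
A_s=e^{-(\beta/2-s)\omega}\,\Pi\,(R_s-\omega)(R_s+K/\beta)^{-1/2}\,,\qquad
A_s'=(R_s+K/\beta)^{1/2}M(s,0)\,.
$$
By \eqref{e6.2}, $\int_0^{\beta/2}(A_s')^*A_s'\,ds\le K$. The Schwarz
inequality, applied to each row of $\Pi X$, thus yields
$\|\Pi X\|_2^2\le K\int_0^{\beta/2}\|A_s\|_2^2\,ds$. The range of $\Pi$ has an
orthonormal basis of at most $C_KN_\beta$ plane waves with
$\varpi<|k|\le K/\beta$. Given $\eps>0$, Lemma~\ref{l4.1} applies to all of
them if first $\beta$ and then $\ell$ is large. It shows that
$$
\|A_s\|_2^2\le C_KN_\beta\Big(\frac\eps\beta
+\frac{C_\eps}{\beta^2}\big(1+\Phi(q_s)/N\big)\Big)\,.
$$
With Lemma~\ref{l6.3} we arrive at
$\langle\|\Pi X\|_2^2\rangle\le C_KN_\beta(\eps+C_\eps\beta^{-1/2})$. Since
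$\eps$ is arbitrary, this part does not contribute in the limit.
\end{proof}

These results combine into the main theorem of the article.

\begin{theorem}[Debye's law]\label{t6.5}
Consider the crystal with any interaction $W$ in any dimension $d\ge1$. Let
$c_i(u)$ be the velocities of sound determined by the elastic constants
$\se''(0)$ of its ground state, and let $\sigma$ be given by \eqref{e1.1}. Let
$\mathsf U(\beta)$ be the expectation value of $H-E_0$ in the Gibbs state and
$\mathsf S(\beta)$ its von Neumann entropy. Then
$$
\frac{\log Z(\beta)}{N\beta^{-d}}\to\sigma\,,\qquad
\frac{\mathsf U(\beta)}{N\beta^{-d-1}}\to d\,\sigma\,,\qquad
\frac{\mathsf S(\beta)}{N\beta^{-d}}\to(d+1)\,\sigma\,,
$$
in the sense that $\lim_{\beta\to\infty}\limsup_{\ell\to\infty}$ of the modulus
of each difference vanishes.
\end{theorem}
\begin{proof}
Fix $j_0\ge1$. Since $M$ and $e^{-\beta\omega}$ are contractions,
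$\|M^j-e^{-j\beta\omega}\|_1\le j\,\|M-e^{-\beta\omega}\|_1$. Together with
Lemma~\ref{l6.1}(i) this gives
$$
\Big|Y-\sum_{j\le j_0}j^{-1}\tr e^{-j\beta\omega}\Big|
\le j_0\,\|M-e^{-\beta\omega}\|_1+Cj_0^{-d}N_\beta\,.
$$
In the limit $\ell\to\infty$, followed by $\beta\to\infty$, the homogeneity of
$\omega$ implies
$$
N_\beta^{-1}\tr e^{-j\beta\omega}\ \longrightarrow\
\int_{\RR^d}\frac{dk}{(2\pi)^d}\,\tr e^{-j\omega(k)}
=\frac{\sigma}{\zeta(d+1)\,j^d}\,.
$$
By Lemma~\ref{l6.1}(iii), $\log Z_\varpi$ lies between the means of $Y$ under
$\PP$ and $\widetilde\PP$. So Lemmas \ref{l6.4} and \ref{l6.2} yield
$$
\limsup_{\beta\to\infty}\,\limsup_{\ell\to\infty}\,
\big|N_\beta^{-1}\log Z(\beta)-\sigma\big|\le C\big(j_0K^{-1/2}+j_0^{-d}+K^{-d}\big)\,.
$$
Sending first $K$ and then $j_0$ to infinity proves the first statement.

The function $\log Z$ is convex, and $\mathsf U=-(\log Z)'$. Hence, for
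$0<\delta<1$,
$$
\frac{\log Z(\beta)-\log Z((1+\delta)\beta)}{\delta}\le\beta\,\mathsf U(\beta)
\le\frac{\log Z((1-\delta)\beta)-\log Z(\beta)}{\delta}\,.
$$
We insert the first statement and let $\delta\to0$; this proves the second one.
The third follows from $\mathsf S=\log Z+\beta\,\mathsf U$.
\end{proof}

\noindent\textbf{Remark:} For $d=n=3$, let $3/\bar c^{\,3}$ be the angular
average of $\sum_ic_i^{-3}$. Then $\sigma=\pi^2/(30\,\bar c^{\,3})$, and the
thermal energy per site is asymptotically $\pi^2T^4/(10\,\bar c^{\,3})$. This
is the integrated form of Debye's heat capacity $2\pi^2T^3/(5\,\bar c^{\,3})$.
For $d=n=1$ the sphere consists of two points, and $\sigma=\pi/(6c_1)$.

\section{Conclusions}

We have shown that the low energy physics of a convex anharmonic quantum
crystal is governed by a single static quantity, the Hessian of its ground
state energy density with respect to the strain. It fixes the energies of the
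one-phonon states, the dynamics on large scales, and the leading thermal
behavior. Since Debye's constant is attained exactly, no other excitations
contribute to the entropy at order $T^d$. None of these results requires a
small parameter.

The limits of the results are as follows. We obtain the asymptotics of the free
energy, energy and entropy. This determines the heat capacity averaged over any
interval $[T,(1+\delta)T]$, but not its value at a sharp temperature.
Theorem~\ref{t5.2} concerns the ground state and times of the order of the
wavelength; it says nothing about the damping of sound at later times. It
asserts the convergence of correlation functions, and we do not claim that the
anharmonic dynamics leaves the resolvent algebra of the lattice invariant.

The essential restriction is convexity. It makes the variational problem of
Sec.~3 uniquely solvable and the periodic orbit in \eqref{e1.2} unique. It also
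excludes vacancies, dislocations and the exchange of atoms. Whether the present
approach extends to non-convex interactions, and to other gapless systems such
as superfluids and antiferromagnets, remains open.

\end{document}
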